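\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{recurrence}[theorem]{Recurrence}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}{Problem}[section]
\newtheorem*{keywords*}{Keywords}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\title{Davenport--Schinzel bounds on the complexity of lower envelopes in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{lower envelope} of a family of functions is their pointwise minimum.
Sharir showed in 1994 that the lower envelope of $n$ semialgebraic functions of $d$ variables, of constant complexity and in general position, has $O(n^{d+\varepsilon})$ faces.
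A long-standing conjecture asserts the bound $O(n^{d-1}\lambda_q(n))$, where $q$ is a constant and $\lambda_q(n)$ is the maximum length of a Davenport--Schinzel sequence of order $q$ on $n$ symbols.
We prove the conjecture for every $d$. That is, the number of faces is at most $n^d2^{O(\alpha(n)^c)}$, where $\alpha$ is the inverse Ackermann function and $c$ is a constant.

The proof carries the notion of a formation over from $(0,1)$-matrices to arrangements of hypersurfaces.
\end{abstract}

\begin{keywords*}
\rm
lower envelope, semialgebraic function, Davenport--Schinzel sequence, formation, inverse Ackermann function
\end{keywords*}

\section{Introduction}

Let $\F$ be a family of $n$ real functions, each defined on a subset of $\R^d$.
The \emph{lower envelope} of $\F$ assigns to a point $x$ the smallest value taken at $x$ by a function from $\F$.
The \emph{minimization diagram} of $\F$ is the partition of $\R^d$ into maximal connected sets, called \emph{faces}, on which the minimum is attained by the same functions.
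A semialgebraic set has \emph{complexity at most $b$} if it is a Boolean combination of at most $b$ polynomial inequalities of degree at most $b$. The complexity of a function is that of its graph.
Many geometric problems reduce to counting the faces for functions of constant complexity; see the book of Sharir and Agarwal~\cite{DSbook}.

For $d=1$ the number of faces is $O(\lambda_q(n))$ for a constant $q$. Here $\lambda_q(n)$ is the maximum length of a \emph{Davenport--Schinzel sequence of order $q$} on $n$ symbols, that is, of a sequence with no two equal neighbors and no alternating subsequence of length $q+2$.
Let $\alpha(n)$ denote the inverse Ackermann function, defined in Section~\ref{sub:distant}.
By the lower bound of Agarwal, Sharir and Shor~\cite{ASS} and the upper bound of Nivasch~\cite{Nivasch},
\begin{equation}\label{eq:ds}
\lambda_{2t+2}(n)=n\cdot 2^{(1/t!)\alpha(n)^t\pm O(\alpha(n)^{t-1})}\qquad\text{for every } t\ge1.
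\end{equation}

For $d\ge2$ it has long been conjectured that the number of faces is $O(n^{d-1}\lambda_q(n))$ for some constant $q$; see~\cite{Sharir94}.
When the graphs are simplices, the maximum is $\Theta(n^d\alpha(n))$ by the results of Pach and Sharir~\cite{PachSharir} and Edelsbrunner~\cite{Edelsbrunner}.
Halperin and Sharir~\cite{HalperinSharir} obtained the bound $n^22^{O(\sqrt{\log n})}$ for $d=2$ when every three graphs have at most two common points. Sharir~\cite{Sharir94} then proved the general bound $O(n^{d+\varepsilon})$ for every $d$ and every $\varepsilon>0$.
Thirty years later, Agarwal, Ezra and Sharir~\cite{AES} improved the bound of Halperin and Sharir to $O(n^2\log^{6+\varepsilon}n)$. They also obtained $O(n^2\log^{11+\varepsilon}n)$ when three graphs may have more common points, under an additional assumption on cross sections.
For $d\ge3$ we know of no published improvement of Sharir's general bound.

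We prove the conjecture in every dimension. As in the earlier papers, faces are counted for functions in general position. The form of this assumption that we need is given in Section~\ref{sub:faces}.

\begin{theorem}\label{thm:faces}
For all $d$ and $b$ there are constants $c$ and $q$ with the following property. The minimization diagram of $n$ partial functions on $\R^d$, of complexity at most $b$ and in general position, has at most
\[
n^d\cdot2^{O(\alpha(n)^c)}\le O(n^{d-1}\lambda_q(n))
\]
faces.
\end{theorem}

The displayed inequality holds with $q=2c+4$ by~\eqref{eq:ds}. The case of simplices shows that the bound cannot be replaced by $O(n^d)$.

Theorem~\ref{thm:faces} is derived in Section~\ref{sub:faces} from a bound on the number of vertices, which needs no general position.
We call $x\in\R^d$ a \emph{proper vertex} of the envelope if the minimum $z$ at $x$ is attained by exactly $d+1$ functions, these are defined and $C^1$ near $x$, their graphs meet transversally at $(x,z)$, and for some $\eta>0$ all the other functions exceed $z+\eta$ wherever they are defined within distance $\eta$ of $x$.
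The following is proved in Section~\ref{sub:vertices}.

\begin{theorem}\label{thm:vertices}
For all $d$ and $b$ there is a constant $c$ such that the lower envelope of $n$ partial functions on $\R^d$ of complexity at most $b$ has at most $n^d2^{O(\alpha(n)^c)}$ proper vertices.
\end{theorem}

Our approach comes from the work of Cibulka and Kyn\v{c}l~\cite{CK} on sets of permutations with bounded VC-dimension.
An \emph{$(r,k)$-formation} in a $(0,1)$-matrix consists of $r$ columns and a partition of the rows into $k$ intervals such that each of the columns has a $1$-entry in each of the intervals.
Building on results of Klazar~\cite{Klazar} and Nivasch~\cite{Nivasch} on sequences, Cibulka and Kyn\v{c}l showed that a formation with many columns appears as soon as the average number of $1$-entries in a column exceeds a suitable function of inverse Ackermann type, and then used the common partition to compare the columns with one another.

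In our setting the columns are the \emph{tracks}, the arcs along which $d$ of the graphs intersect. A \emph{vertex} is a point of $d+1$ graphs, and the $1$-entries are the \emph{visible} vertices, those lying on the envelope. The \emph{distance} of two vertices of a track is the difference of their positions in the sequence of all vertices of the track.
The lemma of Cibulka and Kyn\v{c}l does not apply directly, since the tracks have no common set of rows and since we need the columns of a formation to form a Cartesian product of $d$ sets of functions.
In Section~\ref{sec:formations} we define such formations, show that large ones do not exist, and show how too many visible vertices would produce one.
This leads to the following lemma, proved in Section~\ref{sub:distant}. Generic families are defined in Section~\ref{sub:tracks}.

\begin{lemma}\label{lem:main}
For all $d\ge2$ and $b$ there are $\varepsilon>0$ and a nondecreasing function $\zeta(n)=2^{O(\alpha(n)^{c})}$, with $c$ constant, satisfying the following.
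Let $\F$ be a generic family of $n$ functions and let $\varphi\ge1$ be such that every $\G\subseteq\F$ has at most $\varphi\binom{|\G|}{d}$ visible vertices.
Let $N\ge2$ be an integer. On each track of $\F$, mark some visible vertices whose pairwise distances are at least $N$. Then the total number of marks is at most
\[
\zeta(n)\,n^d\,(1+\varphi N^{-\varepsilon}).
\]
\end{lemma}

Theorem~\ref{thm:vertices} follows from Lemma~\ref{lem:main} by the charging scheme of Halperin and Sharir~\cite{HalperinSharir,Sharir94}.
In their analysis the number of marks is bounded, in effect, by $O(\varphi n^d)$, and the resulting loss of a constant factor in every round of a recursion accumulates to $n^{\varepsilon}$. The factor $N^{-\varepsilon}$ lets us bound $\varphi$ with no recursion on $n$.
We also use the sampling technique of Clarkson and Shor~\cite{ClarksonShor} and separators in planar graphs.

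Our constant $q$ comes from Ramsey's theorem and is very large.

\begin{problem}
For fixed $d$, can $q$ in Theorem~\ref{thm:faces} be bounded by a polynomial in $b$?
\end{problem}

Throughout, constants depend only on $d$ and $b$, and $\log$ is the binary logarithm. We freely use the standard facts that quantifier elimination, cylindrical decomposition into $C^1$ cells and triangulation turn boundedly many sets of bounded complexity into boundedly many sets of bounded complexity~\cite{BPRbook,vdDries}.

\section{Formations}\label{sec:formations}

\subsection{Tracks in arrangements}\label{sub:tracks}

Let $d\ge2$ and let $\F$ be a family of $n$ continuous functions $\R^d\to\R$ of complexity at most $b$. For nonempty $A\subseteq\F$ let $T_A\subseteq\R^{d+1}$ be the intersection of the graphs of the functions from $A$. The letter $\sigma$ always denotes a set of $d-1$ functions and $\ell$ a set of $d$ functions.
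The family is \emph{generic} if it has the following properties.
\begin{itemize}
\item[(G1)] The dimension of $T_A$ is at most $d+1-|A|$. In particular, $T_A$ is empty for $|A|>d+1$.
\item[(G2)] If $|A|=d+1$, then near every point of $T_A$ the functions from $A$ are $C^1$ and their graphs meet transversally.
\item[(G3)] Every $T_\sigma$ is partitioned into $O(1)$ \emph{sheets}, each homeomorphic to a subset of the plane. Every $T_\ell$ is partitioned into $O(1)$ open arcs, the \emph{tracks of $\ell$}, and $O(1)$ points that lie on no further graph. The first coordinate is constant or strictly monotone along each track. If $\sigma\subset\ell$, then each track of $\ell$ is contained in one sheet of $\sigma$; we say that it \emph{belongs} to this sheet.
\end{itemize}
A subfamily of a generic family is generic, with the inherited sheets and tracks.

\begin{lemma}\label{lem:generic}
For almost every $\theta\in\R^{\F}$, the family $\{f+\theta_f:f\in\F\}$ is generic.
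\end{lemma}

\begin{proof}
Let $A=\{f_0,\dots,f_j\}$. After the shift, $T_A$ projects bijectively onto a fiber of the semialgebraic map $(f_1-f_0,\dots,f_j-f_0)\colon\R^d\to\R^j$. Almost all fibers have dimension at most $d-j$, which gives (G1).
The functions are $C^1$ outside a closed set of dimension less than $d$. For $j=d$, almost all fibers avoid this set and, by Sard's theorem, also the critical points. This gives (G2).

For (G3) we regard the shifts as additional coordinates, placed first. For every $\sigma$ take a cylindrical decomposition of $\R^\sigma\times\R^{d+1}$ compatible with the set whose fibers are the sets $T_\sigma$. For every $\ell$ do the same in $\R^\ell\times\R^{d+1}$, compatibly also with the cells already chosen for the subsets $\sigma\subset\ell$.
The fibers of the cells give the sheets, the tracks and the remaining points. A one-dimensional cylindrical cell either has constant first coordinate or is a graph over an interval of the first axis.
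The remaining points of $T_\ell$ depend only on the shifts of the functions from $\ell$. Hence, for $g\notin\ell$, only finitely many values of $\theta_g$ put one of them on the graph of $g+\theta_g$.
\end{proof}

From now on $\F$ is generic. It has $O(n^d)$ tracks, and each track belongs to $d$ sheets.
A \emph{vertex} is a point of $T_A$ with $|A|=d+1$. Let $s\ge1$ be a constant such that each of these sets $T_A$ has at most $s$ points.
A vertex in $T_A$ lies on exactly one track of $A\setminus\{f\}$ for each $f\in A$ and on no other track. We call $f$ the \emph{label} of the vertex on this track. Each label occurs at most $s$ times on a track.

The vertices of a track form a sequence. We use the words \emph{consecutive}, \emph{interval} and \emph{distance} with respect to this sequence.
The \emph{depth} of a vertex is the number of graphs passing strictly below it, and the vertex is \emph{visible} if its depth is $0$.

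If $v$ and $v'$ are consecutive on a track, then a graph passing strictly below $v'$ either passes strictly below $v$ or is the graph of the label of $v$. This gives the first of the following two observations. The second holds because $(1-1/N)^{N-1}\ge1/e$.

\begin{observation}\label{obs:depth}
The depths of consecutive vertices of a track differ by at most $1$.
\end{observation}

\begin{observation}\label{obs:sample}
Let $N\ge2$ be an integer and let $\G$ contain each function from $\F$ independently with probability $1/N$. A vertex of $\F$ of depth less than $N$ is a visible vertex of $\G$ with probability at least $1/(eN^{d+1})$.
\end{observation}

Let $\varphi$ be as in Lemma~\ref{lem:main} and let
\[
V:=\varphi n^d.
\]
The number of visible vertices is at most $V$ and the number of tracks is $O(V)$.

\begin{lemma}{\rm (\cite{ClarksonShor})}\label{lem:cs}
For every integer $N\ge2$, at most $eNV$ vertices have depth less than $N$.
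\end{lemma}

\begin{proof}
The expected number of visible vertices of the family $\G$ from Observation~\ref{obs:sample} is at most $\varphi\binom nd N^{-d}\le VN^{-d}$.
\end{proof}

\subsection{Forbidden formations}\label{sub:forbidden}

Let $h=(h_1,\dots,h_k)$ be a word over the alphabet $\F$. A set $\ell$ \emph{follows} $h$ if some track of $\ell$, traversed in one of its two directions, passes through distinct vertices
\[
w_1,q_1,w_2,q_2,\dots,w_k,q_k
\]
in this order, where $w_r$ has label $h_r$ and $q_r$ is visible for every $r$.
A \emph{transversal} of disjoint sets $A_1,\dots,A_d$ is a set $\ell=\{\ell_1,\dots,\ell_d\}$ with $\ell_i\in A_i$.
An \emph{$(m,k)$-formation} in $\F$ consists of a word $h$ of length $k$ and disjoint $m$-element sets $A_1,\dots,A_d\subseteq\F$ all of whose transversals follow $h$. Thus the word takes the place of the partition of the rows.

We need a bound on the number of sign patterns on a variety, in the following form.

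\begin{theorem}{\rm (\cite{BPR96})}\label{thm:patterns}
Let $W,Z_1,\dots,Z_M\subseteq\R^d$ be semialgebraic sets of bounded complexity, with $\dim W<d$. As $x$ ranges over $W$, the set $\{i:x\in Z_i\}$ takes $O(M^{d-1})$ values.
\end{theorem}

\begin{lemma}\label{lem:grid}
For every $b'$ there is $m=m(d,b,b')$ with the following property. Let $W\subset\R^d$ have complexity at most $b'$ and dimension less than $d$. Let $A_1,\dots,A_d\subseteq\F$ be disjoint $m$-element sets, and let a point $u(\ell)\in W$ be given for each transversal $\ell$. Then there are a transversal $\ell$, a function $g\in\ell$ and a function $f\in(A_1\cup\dots\cup A_d)\setminus\ell$ such that $f(u(\ell))\le g(u(\ell))$.
\end{lemma}

\begin{proof}
Suppose not, and order each $A_i$ arbitrarily. Color every choice of triples $f_i\prec\ell_i\prec g_i$ from $A_i$, $i=1,\dots,d$, by the set of those $i$ for which $f_i(u(\ell))\le g_i(u(\ell))$.
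By the product Ramsey theorem~\cite{GRS}, we can shrink the sets $A_i$ to size $m'$ so that all the choices have the same color, where $m'$ tends to infinity with $m$.
After reversing some of the orders, the inequality holds for every choice and every $i$.

Let $a_i$ be the first element of $A_i$ and let $z(x):=\min_i a_i(x)$. Consider a transversal $\ell$ that uses neither the first nor the last element of any $A_i$, and let $u=u(\ell)$.
By our supposition, $\ell_i(u)<z(u)$. On the other hand, every $g\succ\ell_i$ in $A_i$ satisfies $g(u)\ge a_i(u)\ge z(u)$.
So $\ell_i$ is the last element $f$ of $A_i$ such that $u$ lies in $Z_f:=\{x:f(x)<z(x)\}$.

The $dm'$ sets $Z_f$ therefore have at least $(m'-2)^d$ different patterns on $W$. For large $m'$ this contradicts Theorem~\ref{thm:patterns}.
\end{proof}

\begin{lemma}\label{lem:noformation}
There are constants $m$ and $k\ge2$ such that no generic family contains an $(m,k)$-formation.
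\end{lemma}

\begin{proof}
The \emph{wall} of a set of at most $2s+2$ functions is the set of points of $\R^d$ where two distinct functions from the set are equal. Walls have bounded complexity, and dimension less than $d$ by (G1). Let $m$ be given by Lemma~\ref{lem:grid} for this complexity, and let
\[
k':=sdm^{d+1}+1,\qquad k:=(2s+2)k'.
\]
Suppose that $h,A_1,\dots,A_d$ form an $(m,k)$-formation. For every transversal $\ell$ fix a track and vertices $w_r,q_r$ witnessing that $\ell$ follows $h$.

Say that $f\notin\ell$ \emph{covers} a point of this track if the graph of $f$ passes through the point or below it. If $f$ covers a point $u$ and $q$ is a visible vertex of the track, then the closed arc from $u$ to $q$ contains a vertex with label $f$. Consequently,
\begin{itemize}
\item[$(*)$] if points $u_1,u_2,\dots$ of the track alternate with visible vertices, each $u_j$ being followed by one, then $f$ covers at most $s$ of the points $u_j$.
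\end{itemize}

Split $\{1,\dots,k\}$ into $k'$ intervals $I_1,\dots,I_{k'}$ of size $2s+2$ and let $W_j$ be the wall of $\{h_r:r\in I_j\}$.
Fix $\ell$ and $j$. By $(*)$, each $h_r$ covers at most $s$ of the vertices $w_1,\dots,w_k$. Since $\binom{2s+2}{2}>s(2s+2)$, there are distinct $r,r'\in I_j$ such that $h_r$ does not cover $w_{r'}$ and $h_{r'}$ does not cover $w_r$.
Then $h_r-h_{r'}$ is negative at the projection of $w_r$ to $\R^d$ and positive at the projection of $w_{r'}$. Hence some point $u_j(\ell)$ of the track strictly between $w_r$ and $w_{r'}$ projects into $W_j$.

By Lemma~\ref{lem:grid}, for every $j$ there are a transversal $\ell$ and a function $f\in(A_1\cup\dots\cup A_d)\setminus\ell$ that covers $u_j(\ell)$. There are at most $dm^{d+1}$ pairs $(\ell,f)$, and by $(*)$ each of them serves at most $s$ values of $j$. This contradicts the choice of $k'$.
\end{proof}

\subsection{Formations from combs}\label{sub:combs}

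We fix $m$ and $k$ from Lemma~\ref{lem:noformation}. Let $N_1<\dots<N_k$ be positive integers and let $N_{k+1}:=\infty$.
A \emph{comb of type $(N_1,\dots,N_k)$} is an interval of a track together with visible vertices $p,q_1,\dots,q_k$ of the interval such that $p$ and $q_k$ are its two ends and the distance of $q_r$ from $p$ lies in $[2N_r,N_{r+1})$ for every $r$.
Its \emph{$r$th window} $D_r$ consists of the $N_r$ vertices of the comb whose distance from $p$ lies in $[N_r,2N_r)$. The windows and the vertices $q_r$ appear in the order $D_1,q_1,\dots,D_k,q_k$.
Combs are \emph{disjoint} if no two of them on the same track share a vertex.

We show that many disjoint combs of one type give a formation. For this we apply Frederickson's divisions of planar graphs on every sheet.

\begin{theorem}{\rm (\cite{Frederickson})}\label{thm:division}
For every $\rho\ge1$, every planar graph $G$ with $M$ vertices has a set $R$ of $O(M/\sqrt\rho)$ vertices such that each component of $G-R$ has $O(\rho)$ vertices and $O(\sqrt\rho)$ neighbors in $R$.
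\end{theorem}

\begin{corollary}\label{cor:paths}
Let a planar graph $G$ with $M$ vertices be the union of $P$ paths, with each vertex on at most two of them. For every integer $N\ge1$ and every $t\ge1$ there is a set $R$ of $O((M/N+P)/t)$ vertices such that each component of $G-R$ meets $O(t^2N)$ of the paths.
\end{corollary}

\begin{proof}
Extend each path at one end by $N$ new vertices and apply Theorem~\ref{thm:division} with $\rho=t^2N^2$ to the resulting planar graph. A component contains $O(\rho/N)$ of the extended paths entirely. Any other path that meets the component passes through one of its $O(tN)$ neighbors in $R$.
\end{proof}

\begin{lemma}\label{lem:combs}
There is a constant $\delta>0$ such that every set of disjoint combs of type $(N_1,\dots,N_k)$ has size $O(VN_1^{-\delta})$.
\end{lemma}

\begin{proof}
Let $N:=N_1$ and $t:=N^\delta$, where $\delta$ is chosen at the end. There are at most $(d+1)V$ disjoint combs, so we may assume that $t$ is larger than any given constant.

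\medskip\noindent\emph{Lists.}
For $1\le r\le k$, an \emph{$r$-string} is a maximal interval of a track that consists of vertices of depth less than $4N_r$ and includes a vertex of depth less than $2N_r$. Every $1$-string is contained in an $r$-string.
By Lemma~\ref{lem:cs}, the total size of the $r$-strings is $O(N_rV)$. By Observation~\ref{obs:depth}, an $r$-string contains either at least $N_r$ vertices or all the vertices of its track. Hence there are $O(V)$ $r$-strings.

For a sheet $\pi$ of $\sigma$, let $G_r(\pi)$ be the union of the $r$-strings on the tracks belonging to $\pi$, each string viewed as a path. Two such tracks meet only at vertices, and every vertex in $\pi$ lies on two of them. So $G_r(\pi)$ is planar and Corollary~\ref{cor:paths} applies to it with the parameters $N_r$ and $t$.
Let $R$ be the union of the resulting sets over all $r$ and $\pi$. As every track belongs to $d$ sheets,
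\begin{equation}\label{eq:R}
|R|\le O(V/t).
\end{equation}

Let $v\notin R$ be a vertex of depth less than $2N$ lying in a sheet $\pi$ of $\sigma$. The \emph{list} $L_r(v,\sigma)$ is the set of functions $f$ such that the component of $v$ in $G_r(\pi)-R$ meets an $r$-string on a track of $\sigma\cup\{f\}$. By Corollary~\ref{cor:paths},
\begin{equation}\label{eq:list}
|L_r(v,\sigma)|\le O(t^2N_r).
\end{equation}

Deleting $R$ cuts the $1$-strings into intervals, which we call \emph{pieces}. By~\eqref{eq:R} there are $O(V)$ pieces. A piece on a track belonging to $\pi$ lies in a single component of $G_r(\pi)-R$ for every $r$. Therefore
\begin{itemize}
\item[(P)] if $\sigma\subset\ell$ and $v$ lies on a track of $\ell$, then all the lists $L_r(v,\sigma)$ are determined by $\sigma$ and the piece of this track that contains $v$.
\end{itemize}

\medskip\noindent\emph{Words.}
Each vertex lies in at most $d+1$ of the combs, so $O(V/t)$ combs meet $R$. It suffices to show that fewer than $2V/t$ combs avoid $R$. Suppose the contrary.

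Consider a comb that avoids $R$ and lies on a track of $\ell$, and let $\sigma\subset\ell$. The vertices of the comb from $p$ to the end of $D_r$ have depth less than $2N_r$. So they lie in one component of the corresponding graph $G_r(\pi)-R$, and every track through one of them has an $r$-string through it.
It follows that $L_r(v,\sigma)=L_r(p,\sigma)$ for all $v\in D_1$, and that this list contains the labels of all the vertices of $D_r$.

Let $H_r$ contain each function independently with probability $\min\{1,st/N_r\}$. Call the comb \emph{good} if, for every $r$, some label in $D_r$ lies in $H_r$ and
\begin{equation}\label{eq:short}
|L_r(p,\sigma)\cap H_r|\le t^4\qquad\text{for every }\sigma\subset\ell.
\end{equation}
The window $D_r$ has at least $N_r/s$ distinct labels, so $H_r$ misses them all with probability at most $e^{-t}$. By~\eqref{eq:list} and Markov's inequality, \eqref{eq:short} fails with probability $O(1/t)$.
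Thus the comb is good with probability at least $1/2$, and we fix the sets $H_r$ so that at least $V/t$ combs are good.
To each good comb we assign a word $h$, where $h_r\in H_r$ is a label in $D_r$. Then $\ell$ follows $h$.

\medskip\noindent\emph{Flags.}
A \emph{flag} $\omega$ is a good comb together with a vertex $v(\omega)$ of its first window. There are at least $NV/t$ flags.
Let $h(\omega)$ be the word of the comb, let $f_1(\omega),\dots,f_d(\omega)$ be the functions of its track, listed in a fixed order, and let $f_0(\omega)$ be the label of $v(\omega)$.
Since the combs are disjoint, at most $s$ flags have the same tuple $(f_0,\dots,f_d)$.

For $1\le i\le d$, let $X_i(\omega)$ be the pair consisting of the tuple $(f_j(\omega))_{0\le j\le d,\,j\ne i}$ and the piece containing $v(\omega)$ on the track of these $d$ functions. Each $X_i$ takes $O(V)$ values. Let
\[
\Lambda_i(\omega):=\{f_i(\omega'):\omega'\text{ is a flag with }X_i(\omega')=X_i(\omega)\}.
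\]
We claim the following for every $i\in\{1,\dots,d\}$.
\begin{itemize}
\item[(F1)] The flags with a given value of $X_i$ have at most $t^{4k}$ different words.
\item[(F2)] For $j\in\{1,\dots,d\}\setminus\{i\}$, the set $\Lambda_j(\omega)$ is contained in a set of size $O(t^2N)$ that depends only on $j$ and $X_i(\omega)$.
\end{itemize}
Write $v=v(\omega)$ and $\sigma_{ij}=\{f_0(\omega),\dots,f_d(\omega)\}\setminus\{f_i(\omega),f_j(\omega)\}$.
By (P), the lists $L_r(v,\sigma_{ij})$ are determined by $X_i(\omega)$ for all $j\ne i$, including $j=0$.
The $r$th letter of $h(\omega)$ lies in $L_r(v,\sigma_{i0})\cap H_r$, so (F1) follows from~\eqref{eq:short}.

For (F2), let $X_j(\omega')=X_j(\omega)$. Then $v(\omega')$ and $v$ lie in one piece on a track of $\sigma_{ij}\cup\{f_i(\omega)\}$, and so $L_1(v(\omega'),\sigma_{ij})=L_1(v,\sigma_{ij})$ by (P).
The vertex $v(\omega')$ has depth less than $2N$, so it lies in a $1$-string on a track of $\sigma_{ij}\cup\{f_j(\omega')\}$. Hence $f_j(\omega')\in L_1(v,\sigma_{ij})$, and (F2) follows from~\eqref{eq:list}.

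\medskip\noindent\emph{Boxes.}
We build a formation one set at a time, as in the argument of Erd\H{o}s~\cite{Erdos} for complete partite hypergraphs.
For $0\le i\le d$, an \emph{$i$-box} is a tuple $(\omega,A_1,\dots,A_i)$, where $\omega$ is a flag, each $A_j$ is an $m$-element subset of $\Lambda_j(\omega)$, and for all $g_1\in A_1,\dots,g_i\in A_i$ the set
\[
\{g_1,\dots,g_i,f_{i+1}(\omega),\dots,f_d(\omega)\}
\]
has $d$ elements and follows $h(\omega)$.
We show by induction that the number of $i$-boxes is at least
\begin{equation}\label{eq:boxes}
VN^{1+mi}\,t^{-\gamma_i},
\end{equation}
provided that $N\ge t^{\gamma_d}$. Here
\[
\gamma:=4k+2md+1,\qquad\gamma_0:=1,\qquad\gamma_i:=(m+1)(\gamma_{i-1}+\gamma+1).
\]

The $0$-boxes are the flags. Let $i\ge1$, and sort the $(i-1)$-boxes into classes according to the value of
\[
(X_i(\omega),\,h(\omega),\,A_1,\dots,A_{i-1}).
\]
By (F1) and (F2), the number of classes is at most
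\[
O(V)\cdot t^{4k}\cdot O(t^2N)^{m(i-1)}\le VN^{m(i-1)}t^{\gamma}.
\]
So at least half of the $(i-1)$-boxes lie in classes of size at least $Nt^{-\gamma_{i-1}-\gamma}/2$.
The members of one class have distinct flags, and these agree in all $f_j$ with $j\ne i$. In a class of the stated size, $f_i$ therefore takes at least
\[
\frac{Nt^{-\gamma_{i-1}-\gamma}}{2s}\ge my
\]
values, where $y:=Nt^{-\gamma_{i-1}-\gamma-1}\ge1$.
Appending any $m$-element set $A_i$ of these values to any member of the class gives an $i$-box. There are at least $y^m$ choices of $A_i$, and \eqref{eq:boxes} follows.

Let $\delta:=1/\gamma_d$. Then $N=t^{\gamma_d}$, and so a $d$-box exists. Its sets $A_1,\dots,A_d$ are disjoint, because every choice of one element from each gives $d$ distinct functions. Together with $h(\omega)$ they form an $(m,k)$-formation, contrary to Lemma~\ref{lem:noformation}.
\end{proof}

\section{Upper bounds}

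\subsection{Numbers of distant vertices on tracks}\label{sub:distant}

In this section we prove Lemma~\ref{lem:main}. Summing Lemma~\ref{lem:combs} over all types made of powers of two would lose a power of $\log n$. We show that a much smaller set of types is enough.

The \emph{Ackermann hierarchy} is given by $\mathsf A_1(y)=2y$ and $\mathsf A_i(y)=\mathsf A_{i-1}^{(y)}(1)$, where the superscript denotes iteration. We let $\alpha(n):=\min\{i:\mathsf A_i(3)\ge n\}$.
The next lemma is a one-sided variant of the stabbing of interval chains by Alon, Kaplan, Nivasch, Sharir and Smorodinsky~\cite{AKNSS}. Nested partitions like those in its proof go back to Tarjan~\cite{Tarjan}.

\begin{lemma}\label{lem:chains}
Let $M\ge1$ and $r\ge2$ be integers and let $a:=\alpha(M)+1$. There are sets of integers $Q(0),Q(1),\dots$ with $|Q(x)|\le a(x+1)$ satisfying the following. For every $Y\subseteq\{0,\dots,M-1\}$ with $|Y|>(a+1)^{r-2}$ there are $y_1,\dots,y_r\in Y$ and $x_2,\dots,x_r\in Q(y_1)$ such that
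\[
y_1<x_2\le y_2<x_3\le y_3<\dots<x_r\le y_r.
\]
\end{lemma}

\begin{proof}
We define partitions $\mathcal P_0,\mathcal P_1,\dots$ of the nonnegative integers into intervals. The partition $\mathcal P_0$ consists of singletons. We form $\mathcal P_i$ from left to right, letting the interval that starts at $y$ be the union of $y+2$ intervals of $\mathcal P_{i-1}$, called its \emph{children}.
This interval is $[y,E_i(y))$, where $E_0(y)=y+1$ and $E_i(y)=E_{i-1}^{(y+2)}(y)$.
By induction, $E_i(y)\ge\mathsf A_i(y)$ for $i,y\ge1$. We have $E_2(0)=6=\mathsf A_1(3)$, and $E_{i+1}(0)=E_i(E_i(0))\ge\mathsf A_i(3)$ for $i\ge2$. So the first interval of $\mathcal P_a$ contains $\{0,\dots,M-1\}$.

For $1\le i\le a$, take the interval of $\mathcal P_i$ containing $x$, and let $\mathcal S_i(x)$ be the set of its children lying entirely to the right of $x$. Then $|\mathcal S_i(x)|\le x+1$, and the intervals in $\mathcal S_1(x),\dots,\mathcal S_a(x)$ are pairwise disjoint. Let $Q(x)$ be the set of their left ends.

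For $y\in Y$, let $\nu_i(y)$ be the number of intervals in $\mathcal S_i(y)$ that meet $Y$. Given the interval of $\mathcal P_i$ containing $y$, the number $\nu_i(y)$ identifies the child containing $y$. Hence the vector $(\nu_1(y),\dots,\nu_a(y))$ determines $y$.
At most $(a+1)^{r-2}$ such vectors have sum at most $r-2$. So for some $y_1\in Y$, at least $r-1$ of the intervals in $\mathcal S_1(y_1),\dots,\mathcal S_a(y_1)$ meet $Y$. From $r-1$ of them, in increasing order, take the left end $x_j$ and an element $y_j\in Y$.
\end{proof}

\begin{observation}\label{obs:scales}
Every set $Z$ of $16^K$ integers has an element $p$ such that $\lfloor\log|z-p|\rfloor$ takes at least $K$ values as $z$ ranges over the elements of $Z$ on one side of $p$.
\end{observation}

\begin{proof}
Let $Z_0:=Z$. Cut the convex hull of $Z_i$ into four equal parts and let $Z_{i+1}$ be the largest of their intersections with $Z_i$. Choose $p\in Z_{2K}$.
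For $i<2K$, the set $Z_i$ has positive diameter $\Delta_i$, and one of its two extreme elements is at distance between $\Delta_i/2$ and $\Delta_i$ from $p$. Each of these $2K$ distances is at most half of the previous one, and $K$ of the chosen elements lie on the same side of $p$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Every track has at most $sn$ vertices. We use Lemma~\ref{lem:chains} with $M:=sn$ and $r:=2k-1$, so that $a=\alpha(n)+O(1)$. Let $K:=(a+1)^{2k-3}+1$.
On each track, split the marked vertices into \emph{runs} of $16^K$ successive ones, leaving fewer than $16^K$ unused.

Apply Observation~\ref{obs:scales} to the positions of the vertices of a run. We get a vertex $p$, a direction along the track and a set $Y$ of $K$ integers such that, for every $y\in Y$, the run has a vertex in this direction whose distance from $p$ lies in $[2^y,2^{y+1})$. All elements of $Y$ are at least $\lfloor\log N\rfloor\ge1$.

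Take $y_j$ and $x_j$ from Lemma~\ref{lem:chains} and put $x_1:=y_1$. For $1\le i\le k$, let $N_i:=2^{x_{2i-1}-1}$ and let $q_i$ be a vertex of the run corresponding to $y_{2i-1}$.
We have $x_{2i-1}\le y_{2i-1}$, and $y_{2i-1}\le x_{2i+1}-2$ for $i<k$. So the distance of $q_i$ from $p$ lies in $[2N_i,N_{i+1})$, and the interval from $p$ to $q_k$ is a comb of type $(N_1,\dots,N_k)$.

The combs obtained from different runs are disjoint. For a given value $x$ of $x_1$, at most $(a(x+1))^{k-1}$ types occur. By Lemma~\ref{lem:combs}, the number of runs is at most
\[
\sum_{x\ge\lfloor\log N\rfloor}(a(x+1))^{k-1}\cdot O(V2^{-\delta x})\le O(a^{k-1}VN^{-\delta/2}).
\]
The number of marks is at most $16^K$ times the sum of the number of tracks and the number of runs. This proves the lemma with $\varepsilon=\delta/2$ and $\zeta(n)=2^{C\alpha(n)^{2k}}$ for a large constant $C$.
\end{proof}

\subsection{Numbers of vertices of envelopes}\label{sub:vertices}

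Let $\F$, $\varphi$ and $V=\varphi n^d$ be as in Section~\ref{sub:tracks}. Following Halperin and Sharir~\cite{HalperinSharir,Sharir94}, we define the \emph{index} of a vertex $v\in T_A$, where $|A|=d+1$, as the number of points of $T_A$ with larger first coordinate than $v$.
Let $M_j$ be the maximum, over all $\G\subseteq\F$, of the number of visible vertices of $\G$ with index less than $j$. Then $M_0=0$, and $\F$ has at most $M_s$ visible vertices.

\begin{recurrence}\label{rec:index}
For all integers $j\ge1$ and $N\ge2$,
\[
M_j\le\zeta(n)(n^d+VN^{-\varepsilon})+esN^{d+1}M_{j-1}.
\]
\end{recurrence}

\begin{proof}
Fix $\G\subseteq\F$; depths and distances refer to $\G$. Let $v$ be a visible vertex of index less than $j$, lying on the graphs of $f_0,\dots,f_d$.
By (G2), the map $u\mapsto(\nabla f_i\cdot u)_{i=0}^d$, with the gradients taken at $v$, is an isomorphism from $\R^d$ onto $\R^{d+1}/\langle(1,\dots,1)\rangle$. Let $u_i$ be the preimage of the negative of the $i$th unit vector.
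The vectors $u_0,\dots,u_d$ span $\R^d$ and sum to zero, so some $u_i$ has positive first coordinate.
Let $\tau$ be the track through $v$ on which $v$ has label $f_i$. Its projection is tangent to $u_i$. By (G3), the first coordinate strictly increases along $\tau$ in this direction. Immediately after $v$, the graph of $f_i$ passes strictly below $\tau$.

Suppose first that no vertex after $v$ on $\tau$ at distance less than $N$ has label $f_i$. Then none of these vertices is visible, and we mark $v$ on $\tau$. Two marks on one track are at distance at least $N$. By Lemma~\ref{lem:main} applied to $\G$, there are at most $\zeta(n)(n^d+VN^{-\varepsilon})$ marks.

Otherwise we charge $v$ to such a vertex $v'$ with label $f_i$. It lies on the same $d+1$ graphs as $v$, has index less than $j-1$, and has depth less than $N$ by Observation~\ref{obs:depth}.
By Observation~\ref{obs:sample} there are at most $eN^{d+1}M_{j-1}$ such vertices $v'$, and each is charged at most $s$ times.
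\end{proof}

\begin{corollary}\label{cor:generic}
A generic family of $n$ functions has at most $\zeta(n)^{O(1)}n^d$ visible vertices.
\end{corollary}

\begin{proof}
Let $\varphi$ be the maximum, over the subfamilies $\G$ with at least $d$ members, of the number of visible vertices of $\G$ divided by $\binom{|\G|}{d}$. It suffices to show that $\varphi\le\zeta(n)^{O(1)}$.
We may assume that $\varphi\ge1$ and, since $\zeta$ is nondecreasing, that the maximum is attained by $\F$ itself. Then
\begin{equation}\label{eq:extremal}
M_s\ge\varphi\binom nd\ge V/d^d.
\end{equation}
We may also assume that $\zeta(n)\ge2d^d$.

We show by induction on $j\le s$ that there is a constant $c_j$ such that
\begin{equation}\label{eq:Mj}
M_j\le y^{c_j}n^d+V/y\qquad\text{for every }y\ge\zeta(n).
\end{equation}
The case $j=0$ is trivial. For $j\ge1$ let $N:=\lceil(2y^2)^{1/\varepsilon}\rceil$ and $y':=2esN^{d+1}y$. Recurrence~\ref{rec:index} and the induction hypothesis for $y'$ give
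\[
M_j\le yn^d+\frac{V}{2y}+esN^{d+1}(y')^{c_{j-1}}n^d+\frac{V}{2y}.
\]
Both $N$ and $y'$ are bounded by a constant power of $y$, so \eqref{eq:Mj} follows.

Now \eqref{eq:extremal} and \eqref{eq:Mj} with $j=s$ and $y=\zeta(n)$ give $V\le2d^d\zeta(n)^{c_s}n^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vertices}]
For $d=1$ this is the classical bound $O(\lambda_q(n))$~\cite{DSbook} combined with~\eqref{eq:ds}. Let $d\ge2$ and let $P$ be a finite set of proper vertices.
Choose $C$ larger than the absolute values of the envelope on $P$. For $L>0$, replace each $f\in\F$ by its truncated Lipschitz regularization
\[
f^*(x):=\min\Big\{C,\ \inf_{y}\big(\max\{f(y),-C\}+L\|x-y\|\big)\Big\},
\]
where $y$ ranges over the domain of $f$. The function $f^*$ is continuous on all of $\R^d$, and its complexity is bounded independently of $C$ and $L$.

Let $x\in P$ and let $z$ be the value of the envelope at $x$. Points $y$ at distance more than $2C/L$ from the argument do not affect $f^*$. Hence the following holds for large $L$.
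If $f$ attains the minimum at $x$, then $f$ is $L$-Lipschitz and $|f|<C$ in a fixed ball around $x$, and so $f^*=f$ near $x$. For every other $f$ we have $f^*(x)>z$.

Add to the functions $f^*$ small constants given by Lemma~\ref{lem:generic}. By the inverse function theorem, the resulting generic family has a visible vertex near each of the points $(x,z)$, and these vertices are distinct if the constants are small enough. Corollary~\ref{cor:generic} now bounds $|P|$.
\end{proof}

\subsection{Numbers of faces of envelopes}\label{sub:faces}

The passage from vertices to faces is standard; see~\cite{Sharir94,DSbook}. We include it to make the assumption of general position explicit.

For each partial function $f\in\F$ fix a partition of $\R^d$ into $O(1)$ semialgebraic $C^1$ manifolds of bounded complexity, the \emph{strata} of $f$, on each of which $f$ is either $C^1$ or undefined. A stratum is \emph{thin} if its dimension is less than $d$; the other strata are open.
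For $x\in\R^d$, let $B(x)$ be the set of functions with a thin stratum containing $x$, and let $Y(x)$ be the intersection of these strata, or $\R^d$ if there are none.
Let $A(x)$ be the set of functions attaining the envelope of $\F\setminus B(x)$ at $x$; it is empty if none of these functions is defined at $x$.

The family is in \emph{general position} if thin strata of distinct functions always meet transversally and, for every $x$, the graphs of the restrictions to $Y(x)$ of the functions from $A(x)$ meet transversally over $x$. By Sard's theorem, this holds after almost every choice of translations of the graphs in $\R^{d+1}$. Writing $j=\dim Y(x)$, we then have
\begin{equation}\label{eq:AB}
|B(x)|\le d-j\qquad\text{and}\qquad|A(x)|\le j+1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:faces}]
Call $x$ a \emph{corner} if $|A(x)|=\dim Y(x)+1$. We first count the corners.
By~\eqref{eq:AB}, there are $O(n^{d-j})$ choices of $B=B(x)$ and $Y=Y(x)$ with $\dim Y=j$. Split $Y$ into $O(1)$ $C^1$ cells. Each cell $Y'$ is mapped diffeomorphically onto an open subset of some $\R^i$, $i\le j$, by a coordinate projection.

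Let $i\ge1$ and let $x\in Y'$ be a corner with these $B$ and $Y$. The differences of the functions from $A(x)$ have rank $j$ on the tangent space of $Y$ at $x$, hence rank $i$ on that of $Y'$. So some $i+1$ of these functions have transversal graphs over $Y'$.
Keep each function from $\F\setminus B$ with probability $1/2$. With probability at least $2^{-d-1}$, exactly these $i+1$ members of $A(x)$ are kept, and then $x$ is a proper vertex of the envelope of the kept functions restricted to $Y'$.
By Theorem~\ref{thm:vertices} in dimension $i$, the cell $Y'$ contains at most $n^i2^{O(\alpha(n)^c)}$ such corners for a suitable constant $c$. This is trivially true for $i=0$ as well. In total there are at most $n^d2^{O(\alpha(n)^c)}$ corners.

Call two points \emph{equivalent} if they lie in the same strata, have the same set $A(x)$, and have the same functions attaining the envelope. We count the connected components of the equivalence classes. They refine the faces, also under the convention that faces are subdivided along the boundaries of the domains.

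Order $\R^d$ lexicographically by $(\|x\|,x_1,\dots,x_d)$ and charge each component to the smallest point $x$ of its closure.
Near $x$, the equivalence is the same as for the subfamily $\G=A(x)\cup B(x)$, which has at most $d+1$ members. For each such $\G$ fix a semialgebraic triangulation of $\R^d$ into $O(1)$ open simplices of bounded complexity, compatible with the classes of $\G$.
The point $x$ has arbitrarily small neighborhoods that meet every simplex in a connected set, and each of these sets lies in a single component. Therefore $x$ is charged $O(1)$ times, and it is a strict local minimum of the order on the closure of some simplex.

The strict local minima on the closure of a simplex form a semialgebraic set of bounded complexity that contains no arc, so there are $O(1)$ of them.
If $x$ is not a corner, then $|\G|\le d$ by~\eqref{eq:AB}. Hence only $O(n^d)$ points other than corners are charged, and the theorem follows.
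\end{proof}

\end{document}
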